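# Learning graphical models of bounded treewidth in polynomial time with near-optimal sample complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $w$, we learn any discrete or Gaussian graphical model on an unknown $n$-vertex graph of treewidth $w$, to Kullback–Leibler error $\varepsilon$, in polynomial time from $\tilde O(n/\varepsilon)$ samples. No positivity, minimum edge strength, degree bound or condition number is assumed. With only $\tilde O(r\log^2 n/\varepsilon)$ samples, the same estimator is accurate on every marginal of $r$ variables. It outputs a model of width $O(w)$ with hidden variables, in which exact inference is efficient. We also show that outputting a model in the original class is NP-hard for $w\ge3$ when the alphabet size is part of the input. The statistical step adapts the empirical-prior posterior over block configurations of Liu, Martin and Shen.

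## 1. The problem and previous results

Let $V=\{1,\dots,n\}$ with $n\ge2$. A tree decomposition of a graph $G$ on $V$ assigns a bag of vertices to each node of a tree. Every edge of $G$ must lie in a bag, and the nodes whose bags contain a given vertex must form a nonempty subtree. The graph has *treewidth at most $w$* if all bags can have size at most $w+1$.

A distribution is *Markov to $G$* if $X_A$ and $X_B$ are independent given $X_S$ whenever $S$ separates $A$ from $B$ in $G$. This holds whenever the density factorizes over the cliques of $G$.

We observe $m$ independent samples from a distribution $P$ that is Markov to an unknown graph $G$ of treewidth at most $w$. We consider two cases.

- **Discrete:** $P$ lives on $[k]^V$ with $k\ge2$. Zero probabilities are allowed.
- **Gaussian:** $P$ is centered Gaussian with an arbitrary nonsingular covariance.

Can $P$ be learned in polynomial time, and from nearly as few samples as an unrestricted estimator needs? The best previous results are the following.

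**Trees.** For $w=1$, the Chow–Liu algorithm [11] is sample-optimal in total variation for binary variables [13]. It reaches KL error $\varepsilon$ with $\tilde O(k^3n/\varepsilon)$ samples [4]. Mixtures of trees reduce $k^3$ to $k^2$ [3], and Gaussian trees are treated in [23].

**Larger treewidth.** In exponential time, $\tilde O(k^{w+1}n/\varepsilon)$ samples suffice [3]. Maximum likelihood is NP-hard for $w\ge2$ [22]. The polynomial-time guarantees of Narasimhan and Bilmes [19] and of Chechetka and Guestrin [9] require *strong connectivity*, a lower bound on conditional mutual informations, and they deteriorate as that bound tends to zero. General methods for Markov random fields [1, 17] require bounds on interaction strengths or conditional probabilities.

**Known skeleton.** Choo, Yang, Bhattacharyya and Canonne [10] ask whether polytrees of bounded in-degree are computationally hard to learn in the realizable setting. They give an efficient algorithm when the undirected skeleton is supplied. This was extended to a supplied chordal skeleton in [3].

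**Small marginals.** Bresler and Karzand [8] studied learning a tractable model whose small marginals are accurate when $m\ll n$. Boix-Adserà, Bresler and Koehler [7] solved this optimally for tree Ising models without external field. Their guarantee for $r$ variables is $r2^r$ times the pairwise total variation error.

To our knowledge, even for binary variables and $w=2$, no algorithm was known to learn the whole class with polynomial time and sample size.

## 2. Results

Throughout, $w\ge1$, logarithms without a subscript are natural, and
$$b=w+1,\qquad L=(1+\log_2 n)(2+\log_2 b).$$
The letters $c,c_0,c_1$ denote absolute constants. Running times count real arithmetic operations, including evaluations of $\log$ and $\Gamma$.

**Theorem 1.** Let $\beta\in(0,1)$. Assume $m\ge2$ in the discrete case and $m\ge cw^3\log(n/\beta)$ in the Gaussian case. Given $w$, $\beta$ and the samples, an algorithm outputs a distribution $Q$ such that, with probability at least $1-\beta$,
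$$\mathrm{KL}(P_U\|Q_U)\le \rho\,|U|\qquad\text{simultaneously for all }U\subseteq V,$$
where
$$\rho=\frac{c\log n}{m}\times\begin{cases} w^4\big(k^{3w+3}+w^2\log(n/\beta)\big)\log(km)&\text{(discrete)},\\ w^5\log(n/\beta)&\text{(Gaussian)}.\end{cases}$$
The output is the visible marginal of a junction-tree model with hidden variables. This model has at most $nL$ bags, each containing at most $4w+4$ variables. The running time is $(2w)^{O(w)}(m+k^{4w+4})\,n^{3w+3}$, with the $k$ term omitted in the Gaussian case.

The junction-tree algorithm therefore samples from $Q$ and evaluates any marginal or conditional probability exactly in polynomial time.

Fix $k$ and $w$, and take $\beta=1/n$. Theorem 1 has three consequences.

1. **The full distribution.** KL error $\varepsilon$ needs only $O(n\varepsilon^{-1}\log^2n\,\log(n/\varepsilon))$ samples, or $O(n\varepsilon^{-1}\log^2 n)$ for Gaussians. Already for binary trees, $\Omega(n\varepsilon^{-1}\log n)$ samples are necessary, by [7] and Pinsker's inequality.

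2. **Small marginals.** With $\tilde O(r\varepsilon^{-1}\log^2n)$ samples, every marginal of $r$ variables has KL error at most $\varepsilon$. This covers external fields, general alphabets and graphs with cycles.

3. **Unknown skeletons.** A polytree of in-degree $d$ is Markov to a graph of treewidth at most $d$: use the bags $\{v\}\cup\mathrm{pa}(v)$. A chordal skeleton of in-degree $d$ has cliques of size at most $d+1$. Adding the parents of its members to each bag of a clique tree gives treewidth below $(d+1)^2$. Both classes are thus efficiently learnable without the skeleton. This answers the question of [10] when improper outputs are allowed.

The hidden variables can be removed at the price of logarithmic width.

**Theorem 2.** On the same event, $Q$ yields a junction-tree distribution $Q^\circ$ on $V$, with no hidden variables and bags of size at most $bL$, such that
$$\mathrm{KL}(P\|Q^\circ)\le 2bL^2n\rho.$$
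For fixed $k$ and $w$, it is computable in polynomial time.

Some relaxation of the output class is necessary.

**Theorem 3.** Fix $w\ge3$. Suppose a randomized algorithm runs in time $\mathrm{poly}(n,k,1/\varepsilon)$ on samples from any discrete $P$ of treewidth at most $w$. Suppose that, with probability at least $2/3$, it outputs a graph of treewidth at most $w$ to which some $Q$ with $\mathrm{TV}(P,Q)\le\varepsilon$ is Markov. Then $\mathrm{NP}=\mathrm{RP}$.

### Method and credit

Liu, Martin and Shen [18] cut a sequence into blocks using three ingredients: a complexity prior on configurations, a conjugate prior centered at each block's best fit, and a fractional power of the likelihood. Centering at the data makes a block's marginal likelihood equal to its tempered best fit, up to a factor depending only on its dimension. No bound on the parameters is then needed.

Section 4 applies this construction to blocks of conditionally independent variables. The resulting score is also a fractional marginal likelihood in the sense of O'Hagan [20]. For discrete variables, a conditional independence test of comparable resolution appears in [4].

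Section 5 extends a local-to-global inequality of [9] to all marginals, using a common-ancestor closure as in [12]. Section 6 uses recursive balanced separation [6, 21]. The new step there is to *draw a fresh hidden copy* of each separator variable that belongs to another branch of the recursion. Separators found from noisy data then need not be mutually consistent. This resembles the reuse of guards in hypertree decompositions [16].

## 3. Notation and standard facts

Let $h(A)$ be the entropy of $X_A$ under $P$, or its differential entropy in the Gaussian case. Put $h(A\mid S)=h(A\cup S)-h(S)$. For disjoint $A,B$, put
$$I(A;B\mid S)=h(A\mid S)-h(A\mid B\cup S)\ge0.$$

Let $\mathcal B$ be a family of disjoint subsets of $V\setminus S$, called blocks, that covers $U\setminus S$. Its *defect* is
$$\Delta_{\mathcal B}(U\mid S)=\sum_{F\in\mathcal B}h(U\cap F\mid S)-h(U\mid S).$$
This depends on $U$ only through $U\setminus S$. By the chain rule,
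$$\Delta_{\mathcal B}(U\mid S)=\min_R \mathrm{KL}(P_{U\cup S}\|R), \tag{1}$$
where $R$ ranges over laws that make the blocks independent given $X_S$. The minimizer is $P_S\prod_F P_{U\cap F\mid S}$.

The defect is nonnegative, is nondecreasing in $U$ by data processing, and does not increase when blocks are merged. Expanding the definition gives
$$\sum_{F\in\mathcal B}h\big(Y\cap F\mid S\cup(W\cap F)\big)-h(Y\mid S\cup W)=\Delta_{\mathcal B}(Y\cup W\mid S)-\Delta_{\mathcal B}(W\mid S). \tag{2}$$

Write $\mathsf H^2(p,q)=\int(\sqrt p-\sqrt q)^2$. Then $\mathsf H$ is a metric, $\mathsf H^2\le\mathrm{KL}$, and $\mathsf H^2(p,q)\le\|p-q\|_1$. We use five further facts.

**(F1)** If $p\le Mq$, then $\mathrm{KL}(p\|q)\le(2+\log M)\,\mathsf H^2(p,q)$ [5].

**(F2)** For nonsingular centered Gaussians with $\mathsf H^2\le1$, we have $\mathrm{KL}\le c_0\mathsf H^2$.

To see this, let $\mu_i$ be the eigenvalues of the first covariance relative to the second. Then
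$$\mathrm{KL}=\tfrac12\sum_i(\mu_i-1-\log\mu_i),\qquad -\log(1-\mathsf H^2/2)=\tfrac12\sum_i\log\frac{1+\mu_i}{2\sqrt{\mu_i}}.$$
The assumption forces $\mu_i\in[1/64,64]$. On this interval the two summands are comparable, since both vanish only at $1$, and exactly to second order. Finally, $-\log(1-\mathsf H^2/2)\le \mathsf H^2$.

**(F3)** If $\hat p$ is the empirical law of $m$ samples from a law $p$ on $N$ points, then $\mathbb E\,e^{\alpha m\mathrm{KL}(\hat p\|p)}\le(1-\alpha)^{-(N-1)}$ for $0\le\alpha<1$ [2].

**(F4)** For $m\ge z$, all singular values of an $m\times z$ standard Gaussian matrix lie within $\sqrt z+t$ of $\sqrt m$, with probability at least $1-2e^{-t^2/2}$ [14].

**(F5)** For every nonempty $Y\subseteq V$, there is a set $S$ with $|S|\le b$ such that each component of $G-S$ contains at most $|Y|/2$ vertices of $Y$. Indeed, root a tree decomposition and take the bag of a lowest node whose subtree covers more than half of $Y$.

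## 4. An empirical-prior posterior over block configurations

Let $\hat P$ be the empirical distribution in the discrete case. In the Gaussian case, let it be the centered Gaussian with the empirical second moments. Hats denote quantities computed under $\hat P$. Set
$$\kappa=\begin{cases}k^{3b}&\text{(discrete)},\\ 9b^2&\text{(Gaussian)},\end{cases}\qquad \Lambda=\log\frac{2n^{3b}}{\beta},\qquad \tau=3\kappa+18b\Lambda.$$
In the Gaussian case, the hypothesis of Theorem 1 gives $m\ge10b\tau$ when $c$ is large enough.

**Lemma 4.** With probability at least $1-\beta$,
$$\mathrm{KL}(\hat P_Z\|P_Z)\le\tau/m\qquad\text{for all }Z\subseteq V\text{ with }|Z|\le3b. \tag{3}$$

*Proof.* There are at most $n^{3b}$ nonempty such sets. It suffices to bound each failure probability by $2e^{-\Lambda}$.

In the discrete case, (F3) with $\alpha=1/2$ and Markov's inequality give the bound $2^\kappa e^{-\tau/2}\le e^{-\Lambda}$.

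In the Gaussian case, put $z=|Z|$. The divergence equals $\frac12\sum_{i\le z}(s_i^2-1-2\log s_i)$, where the $\sqrt m\,s_i$ are the singular values of a standard Gaussian matrix. By (F4), except with probability $2e^{-\Lambda}$,
$$(s_i-1)^2\le(2z+4\Lambda)/m\le1/4\qquad\text{for all }i.$$
For $|s-1|\le1/2$ we have $s^2-1-2\log s\le3(s-1)^2$. The divergence is therefore at most $(3z^2+6z\Lambda)/m\le\tau/m$. ∎

Through Section 7 we fix a sample satisfying (3). All remaining arguments in those sections are deterministic.

### The prior

A *window* is a pair $(S,D)$ of disjoint sets with $|S|\le b$ and $1\le|D|\le2b$. A *configuration* is a partition $\mathcal B$ of $D$. It represents the model in which its blocks are independent given $X_S$.

For a block $F$, let $\mathcal L_F(\theta)$ be the conditional likelihood of the observations of $X_F$ given those of $X_S$.

- In the discrete case, $\theta$ is an arbitrary conditional probability table. Its dimension is $p_F=k^{|S|}(k^{|F|}-1)$.
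- In the Gaussian case, $\theta=(\Omega,\Gamma)$ with $\Omega\succ0$ specifies the law $N(\Omega^{-1}\Gamma x_S,\Omega^{-1})$. Its dimension is $p_F=|F|(|F|+1)/2+|F||S|$.

In both cases the parameter set is convex and $\log\mathcal L_F$ is concave. The maximum of $\mathcal L_F$ is attained and equals
$$\hat{\mathcal L}_F=e^{-m\hat h(F\mid S)}.$$
Also, $\sum_{F\in\mathcal B}p_F\le\kappa$ for every configuration.

Give $\theta$ the empirical prior
$$\Pi_F(d\theta)\propto\mathcal L_F(\theta)^{1/2}\,d\theta.$$
This conjugate prior has its mode at the best fit. In the sequence model, a prior proportional to a power of the likelihood is exactly the data-centered normal prior of [18]. Combining it with the likelihood to the power $1/2$ gives the marginal likelihood
$$M_F=\int\mathcal L_F^{1/2}\,d\Pi_F=\frac{\int\mathcal L_F\,d\theta}{\int\mathcal L_F^{1/2}\,d\theta}.$$
These are finite Dirichlet or normal–Wishart integrals, available in closed form.

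**Lemma 5.** $\;2^{-p_F}\hat{\mathcal L}_F^{1/2}\le M_F\le\hat{\mathcal L}_F^{1/2}$.

*Proof.* The upper bound is immediate. If $\hat\theta$ is a maximizer, concavity gives
$$\mathcal L_F\big((\theta+\hat\theta)/2\big)\ge\hat{\mathcal L}_F^{1/2}\,\mathcal L_F(\theta)^{1/2}.$$
Integrate over $\theta$. By a change of variables and convexity of the parameter set, the left side integrates to at most $2^{p_F}\int\mathcal L_F$. ∎

Give configurations the prior weight $e^{\tau|\mathcal B|}$. Here more blocks mean a simpler model, and every merger costs a factor $e^{-\tau}$. Let $\hat{\mathcal B}(S,D)$ be a posterior mode, that is, a maximizer of
$$\sigma(\mathcal B)=\tau|\mathcal B|+\sum_{F\in\mathcal B}\log M_F.$$
By Lemma 5,
$$\sigma(\mathcal B)=\tau|\mathcal B|-\tfrac m2\hat\Delta_{\mathcal B}(D\mid S)-\tfrac m2\hat h(D\mid S)-r_{\mathcal B},\qquad 0\le r_{\mathcal B}\le\kappa. \tag{4}$$

We also need estimates $\tilde P_Z$ of small marginals. In the discrete case use the add-one estimate
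$$\tilde P_Z(x)=\frac{m\hat P_Z(x)+1}{m+k^{|Z|}}.$$
In the Gaussian case use $\tilde P_Z=\hat P_Z$. These are, respectively, the posterior mean and mode of the same construction with $S=\emptyset$.

Finally, for a sufficiently large $c_1$, define
$$\delta=\begin{cases}c_1b^2\tau\log(km)/m&\text{(discrete)},\\ c_1b\tau/m&\text{(Gaussian)}.\end{cases}$$

**Lemma 6.** For every window $(S,D)$ and every $Z$ with $|Z|\le3b$:

(a) each block of $\hat{\mathcal B}=\hat{\mathcal B}(S,D)$ lies in one component of $G-S$;

(b) $\Delta_{\hat{\mathcal B}}(D\mid S)\le\delta$;

(c) $\mathrm{KL}(P_Z\|\tilde P_Z)\le\delta$.

*Proof.* (a) Otherwise some block $F$ splits into nonempty sets $F_1,F_2$ that are independent given $X_S$ under $P$. Apply (1) to $\hat P$, with $R=P_{F\cup S}$. By (3), this gives $\hat I(F_1;F_2\mid S)\le\tau/m$. By (4), splitting $F$ raises the score by at least $\tau-\tau/2-\kappa>0$, a contradiction.

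(b) Compare $\hat{\mathcal B}$ with the one-block configuration in (4). This gives
$$m\hat\Delta_{\hat{\mathcal B}}(D\mid S)\le2\tau(2b-1)+2\kappa\le4b\tau.$$
Let $R=\hat P_S\prod_{F\in\hat{\mathcal B}}\hat P_{F\mid S}$, taking undefined discrete conditionals to be uniform. By (1), (3) and the triangle inequality,
$$\mathsf H^2(P_{S\cup D},R)\le2\tau/m+8b\tau/m\le10b\tau/m.$$
In the Gaussian case this is at most $1$, so (F2) and (1) prove (b).

In the discrete case, mix each of the at most $2b+1$ factors of $R$ with the uniform law, giving the uniform law weight $1/m$. The resulting law $R'$ still makes the blocks conditionally independent. It satisfies
$$R'\ge(km)^{-3b},\qquad R'\ge(1-1/m)^{2b+1}R.$$
The second inequality gives $\|R'-R\|_1\le2(2b+1)/m$, hence $\mathsf H^2(P_{S\cup D},R')\le21b\tau/m$. By (1) and (F1),
$$\Delta_{\hat{\mathcal B}}(D\mid S)\le\big(2+3b\log(km)\big)\,21b\tau/m\le\delta.$$

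(c) In the Gaussian case, use (3) and (F2). In the discrete case, $\|\tilde P_Z-\hat P_Z\|_1\le2\kappa/m$, so $\mathsf H^2(P_Z,\tilde P_Z)\le4\tau/m$. Since $\tilde P_Z\ge(km)^{-3b}$, (F1) finishes the proof. ∎

Parts (a) and (b) are the analogues of the no-overfitting and concentration theorems in [18]. Exact structure recovery would need a minimum signal strength, and we never use it.

## 5. From windows to arbitrary sets

For each $S$ with $|S|\le b$, join two vertices of $V\setminus S$ if they share a block of $\hat{\mathcal B}(S,D)$ for some $D$. Let $\mathcal K_S$ be the partition of $V\setminus S$ into the resulting connected components. Write
$$\Delta_S(U)=\Delta_{\mathcal K_S}(U\mid S).$$

**Lemma 7.** Each block of $\mathcal K_S$ lies in one component of $G-S$. Moreover,
$$\Delta_S(U)\le2|U|\delta\qquad\text{for every }U\subseteq V.$$

*Proof.* The first statement follows from Lemma 6(a). The restriction of $\mathcal K_S$ to a window is obtained by merging blocks of $\hat{\mathcal B}(S,D)$. So Lemma 6(b) gives
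$$\Delta_S(D)\le\delta\qquad\text{whenever }|D|\le2b. \tag{5}$$

Let $U\neq\emptyset$. Root a tree decomposition of $G$ with bags of size at most $b$. For each $u\in U$, mark one node whose bag contains $u$. Close the marked set under least common ancestors. This gives $r\le2|U|-1$ nodes. List them with ancestors first, and call their bags $B_1,\dots,B_r$.

Put $B_{<i}=\bigcup_{j<i}B_j$. Let $B_i'$ be the bag of the nearest marked proper ancestor of node $i$, with $B'_1=\emptyset$. The path from node $i$ to any earlier marked node passes through that ancestor, because their least common ancestor is marked and lies strictly above node $i$.

It follows that $B_i\setminus B_{<i}=B_i\setminus B_i'$, and that $B_i'$ separates this set from $B_{<i}\setminus B_i'$ in $G$. The Markov property gives
$$h(B_i\mid S\cup B_{<i})=h(B_i\mid S\cup B_i').$$
Since conditioning reduces entropy, every $K\in\mathcal K_S$ satisfies
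$$h\big(B_i\cap K\mid S\cup(B_{<i}\cap K)\big)\le h\big(B_i\cap K\mid S\cup(B_i'\cap K)\big).$$
Applying (2) twice, and then (5), we obtain
$$\Delta_S(B_i\cup B_{<i})-\Delta_S(B_{<i})\le\Delta_S(B_i\cup B_i')-\Delta_S(B_i')\le\delta.$$
Sum over $i$. Since $U\subseteq\bigcup_iB_i$, monotonicity gives $\Delta_S(U)\le r\delta$. ∎

## 6. The estimator and proof of Theorem 1

### The recursion

We build a rooted tree. Each node $t$ carries disjoint sets $(C_t,W_t)$ with $C_t\ne\emptyset$. Its task is to generate the variables in $C_t$ given values for those in $W_t$. The root is $(V,\emptyset)$. At a node $(C,W)$, do the following.

1. If $|W|\le2b$, set $Y=C$ and call this a *size step*. Otherwise set $Y=W$ and call it a *boundary step*.
2. Find $S\subseteq V$ with $|S|\le b$ such that $|K\cap Y|\le|Y|/2$ for all $K\in\mathcal K_S$. Record it as $S_t$.
3. For each $K\in\mathcal K_S$ that meets $C$, create the child $\big(C\cap K,\;S\cup(W\cap K)\big)$.

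A suitable $S$ exists by (F5) and Lemma 7. If (3) fails and none exists, the algorithm returns an arbitrary product distribution.

**Lemma 8.** At every node, $|W|\le3b$, and $|S\cup(W\cap K)|\le3b$ for all $K\in\mathcal K_S$. Every root-to-leaf path has at most $L$ nodes. Consequently,
$$\sum_t|U\cap C_t|\le L|U|\qquad\text{for every }U\subseteq V. \tag{6}$$

*Proof.* At a size step, $|S\cup(W\cap K)|\le b+2b$. At a boundary step, it is at most $b+|W|/2$. The size bounds follow by induction.

A boundary step at least halves the excess $|W|-2b$, which lies in $[1,b]$. So at most $1+\log_2b$ boundary steps occur consecutively. A size step at least halves $|C|$, so a path has at most $1+\log_2n$ size steps. The root is a size step, which gives the bound $L$.

Finally, the sets $C_t$ at any one depth are disjoint. This proves (6). ∎

### The distribution

At a node $t=(C,W)$ with separator $S$, define a law on the coordinates $W\cup S$ by
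$$R_t=\tilde P_S(x_S)\prod_{K\in\mathcal K_S:\ K\cap W\ne\emptyset}\tilde P_{S\cup(W\cap K)}(x_{W\cap K}\mid x_S).$$
Let $q_t(x_{S\setminus W}\mid x_W)$ be its conditional law given $x_W$.

The product has at most $3b$ conditional factors. A conditional divergence is at most the corresponding joint divergence. Thus the chain rule and Lemma 6(c) give
$$\eta_t:=\mathbb E_P\log\frac{P(X_{S\setminus W}\mid X_W)}{q_t(X_{S\setminus W}\mid X_W)}\le \mathrm{KL}(P_{W\cup S}\|R_t)\le\Delta_S(W)+(3b+1)\delta. \tag{7}$$

Working from the leaves upward, define probability kernels
$$Q_t(x_C\mid x_W)=\int q_t(x_{S\setminus W}\mid x_W)\prod_{u\text{ child of }t}Q_u(x_{C_u}\mid x_{W_u})\;dx_{S\setminus(C\cup W)}. \tag{8}$$
The integral is a sum in the discrete case. The definition is valid because $C$ is the disjoint union of $C\cap S$ and the sets $C_u$, and each $W_u\subseteq W\cup S$. The output $Q$ is the kernel at the root.

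In words, node $t$ draws new variables indexed by $S\setminus W$. Those indexed by $C\cap S$ are output coordinates. The others are hidden copies, used only in the subtree of $t$. The variables received or drawn at $t$ form a bag of size at most $4b$. Each variable occupies a connected set of bags, and (6) shows that there are at most $nL$ bags. This is the junction tree claimed in Theorem 1.

A graph algorithm would simply discard the part of $S$ outside $C\cup W$. For distributions that step is invalid. For example, a discarded variable may be a copy of a variable in $W$ on which several blocks depend. The hidden copies retain this information.

### The error bound

**Proposition 9.** $\;\mathrm{KL}(P_U\|Q_U)\le12bL\delta\,|U|$ for every $U\subseteq V$.

*Proof.* Put $U_t=U\cap C_t$, and let
$$e_t=\mathbb E_P\log\frac{P(X_{U_t}\mid X_{W_t})}{Q_t(X_{U_t}\mid X_{W_t})}.$$
If $U_t=\emptyset$, then $e_t=0$.

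Otherwise, write $W=W_t$ and $S=S_t$, and let $u$ range over the children of $t$. By (8), $Q_t(x_{U_t}\mid x_W)$ is a marginal of the kernel
$$q_t(x_{S\setminus W}\mid x_W)\prod_uQ_u(x_{U_u}\mid x_{W_u}).$$
Likewise, $P(x_{U_t}\mid x_W)$ is the same marginal of
$$P(x_{S\setminus W}\mid x_W)\,P(x_{U_t\setminus S}\mid x_{W\cup S}).$$
Apply data processing for each $x_W$ and average under $P$. This gives
$$e_t\le\eta_t+\sum_u\big(e_u+h(U_u\mid W_u)\big)-h(U_t\mid W\cup S).$$
By (2), the entropy terms add up to $\Delta_S(U_t\cup W)-\Delta_S(W)$. Substituting (7) cancels $\Delta_S(W)$. Lemma 7 then yields
$$e_t-\sum_ue_u\le\Delta_S(U_t\cup W)+(3b+1)\delta\le(2|U_t|+9b+1)\delta\le12b|U_t|\delta.$$
The resulting inequality is trivially true when $U_t=\emptyset$. Sum it over all nodes. The left side telescopes to $\mathrm{KL}(P_U\|Q_U)$, and (6) bounds the right side. ∎

*Proof of Theorem 1.* We have $L=O(b\log n)$ and $\Lambda\le4b\log(n/\beta)$. Hence $12bL\delta\le\rho$ for large enough $c$. Lemma 4 and Proposition 9 give the accuracy claim.

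There are $2^{O(b)}n^{3b}$ windows, each with at most $(2b)^{2b}$ configurations. Each window is processed in time $b^{O(b)}(m+\kappa)$. At each of the at most $nL$ nodes, we try at most $(n+1)^b$ separators at cost $O(n)$ each. We then form a table or Gaussian kernel on at most $4b$ variables. Since $b\ge2$, these costs are within the stated bound. ∎

## 7. Removing the hidden variables: proof of Theorem 2

Let $O_t=C_t\cap S_t$. These sets partition $V$. Let $A_t$ be the union of the sets $O_s$ over all proper ancestors $s$ of $t$. Define
$$Q^\circ(x)=\prod_tQ(x_{O_t}\mid x_{A_t}).$$
This is a junction-tree distribution with bags $A_t\cup O_t$ of size at most $bL$. Its factors are obtained by exact inference in $Q$. In the discrete case each has at most $k^{bL}$ entries, which is polynomial in $n$ for fixed $k$ and $w$.

**Claim.** If $t$ has $\ell$ proper ancestors, $Y\subseteq C_t$ and $D\subseteq V\setminus C_t$, then
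$$I(Y;D\mid A_t)\le2\ell\,(|Y|+|D|+b\ell)\,\delta. \tag{9}$$

At the root, $D$ is empty. Suppose the claim holds at $t$. Let $u$ be the child defined by a block $K$, so that $A_u=A_t\cup O_t$. For $Y\subseteq C_u$ and $D\subseteq V\setminus C_u$, put
$$N=|Y|+|D|+b(\ell+1),\qquad D_1=(D\cap C_t)\setminus S_t,\qquad D_2=(D\cup S_t)\setminus C_t.$$
Since $D\subseteq D_1\cup D_2\cup O_t$, the chain rule gives
$$I(Y;D\mid A_u)\le I(Y\cup O_t;D_2\mid A_t)+I(Y;D_1\mid A_u\cup D_2).$$
We have $|O_t|+|D_2|\le|D|+b$, so the first term is at most $2\ell N\delta$ by induction.

In the second term, the conditioning set contains $S_t$. Also $Y\subseteq K$ and $D_1\cap K=\emptyset$. With $E=(Y\cup D\cup A_t)\setminus S_t$, the chain rule and Lemma 7 bound this term by
$$I(E\cap K;E\setminus K\mid S_t)\le\Delta_{S_t}(E)\le2N\delta.$$
This proves the claim.

Now write
$$\mathrm{KL}(P\|Q^\circ)=\Big[\sum_th(O_t\mid A_t)-h(V)\Big]+\sum_t\mathbb E_P\log\frac{P(X_{O_t}\mid X_{A_t})}{Q(X_{O_t}\mid X_{A_t})}.$$
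The last sum has at most $n$ nonzero terms. By Proposition 9 applied to $A_t\cup O_t$, each is at most $12b^2L^2\delta$.

By telescoping, the bracket equals $\sum_tg_t$, where
$$g_t=\sum_{u\text{ child of }t}h(C_u\mid A_t\cup O_t)-h(C_t\setminus O_t\mid A_t\cup O_t).$$
Condition additionally on $S_t$, and use that conditioning reduces entropy:
$$g_t\le\sum_uI(C_u;S_t\mid A_u)+\Big[\sum_uh(C_u\mid A_t\cup S_t)-h(C_t\mid A_t\cup S_t)\Big].$$
For the child defined by $K$, drop $A_t\setminus K$ from the conditioning in its entropy term, keeping $S_t$. By (2), the new bracket is then at most $\Delta_{S_t}(C_t\cup A_t)$. By (9) and Lemma 7,
$$g_t\le\sum_u2L(|C_u|+bL)\delta+2(|C_t|+bL)\delta\le8bL^2|C_t|\delta.$$
Using (6), we conclude that
$$\mathrm{KL}(P\|Q^\circ)\le8bL^3n\delta+12b^2L^2n\delta\le2bL^2n\rho.\qquad∎$$

## 8. Proper learning is hard: proof of Theorem 3

An *item graph* for nonempty sets $A_1,\dots,A_J\subseteq V$ is a graph on $V$ in which every $A_j$ induces a connected subgraph. Gottlob and Greco [15] proved that it is NP-hard to decide whether an item graph of treewidth at most $3$ exists.

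The same holds for each fixed $w\ge3$. Add $w-3$ new vertices, and add every pair containing a new vertex as a set. The new vertices must then be adjacent to all others, which raises the treewidth by exactly $w-3$.

Given an instance, repeat sets so that $J$ is a power of two. Draw a uniform index $j\in[J]$ and an independent fair bit $\xi$. Set
$$X_v=\big(j,\ \xi\cdot\mathbf 1\{v\in A_j\}\big),\qquad v\in V.$$
The resulting law $P$ has alphabet size $2J$, is uniform on $2J$ points, and is easy to sample.

**An item graph gives a model.** Suppose $G$ is an item graph of treewidth at most $w$. Joining its components by bridges, we may assume it is connected. Write $x_v=(j_v,\xi_v)$. The support of $P$ is described exactly by the following constraints.

- At each vertex, $\xi_v=0$ unless $v\in A_{j_v}$.
- On each edge $uv$, $j_u=j_v$. If both endpoints lie in $A_{j_u}$, then also $\xi_u=\xi_v$.

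Thus $P$ factorizes over $G$, and the learner's guarantee applies.

**An accurate model gives an item graph.** Suppose $Q$ is Markov to $G'$ and $\mathrm{TV}(P,Q)\le1/(5J)$. Assume that some $A_j$ splits into nonempty parts $A',A''$ with no edge of $G'$ between them.

Let $x^0,x^1$ be the two support points with index $j$. They agree outside $A_j$. Exchanging their coordinates on $A'$ gives two points $y^0,y^1$ outside the support of $P$. Under $Q$, the variables $X_{A'}$ and $X_{A''}$ are independent given $X_{V\setminus A_j}$. Hence
$$Q(x^0)Q(x^1)=Q(y^0)Q(y^1).$$
But $Q(x^i)\ge3/(10J)$ and $Q(y^i)\le2/(10J)$ for $i=0,1$, a contradiction. So $G'$ is an item graph.

Run the learner for its allotted time with $\varepsilon=1/(5J)$. Accept exactly when its output is an item graph of treewidth at most $w$, which can be checked in polynomial time for fixed $w$. A yes-instance is accepted with probability at least $2/3$, and a no-instance is never accepted. Therefore $\mathrm{NP}=\mathrm{RP}$. ∎

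## 9. What remains open

For fixed $k$ and $w$, the sample complexity in Theorem 1 is optimal only up to logarithmic factors. For trees, the earlier algorithms remain sharper in the settings they cover. Our alphabet dependence is $k^{3w+3}$, whereas exponential time achieves $k^{w+1}$. We assume that $P$ belongs to the model class. Finally, Theorem 3 uses a growing alphabet, so it leaves open proper learning for constant $k$, for Gaussians, and for $w=2$.
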